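# Maximum matchings of diluted random graphs: entropy and augmenting paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the maximum matchings of the Erdős–Rényi graph $G(n,c/n)$. For every $c>0$, we prove that their number is $e^{ns(c)+o(n)}$, where $s(c)$ is the integral of $\log|x|$ against the limiting spectral measure with its atom at $0$ removed. This is the ground-state entropy predicted by Zdeborová and Mézard. We also prove that, with high probability, every non-maximum matching has an augmenting path of length $O(\log n)$ if $c\ne e$, and that this fails if $c=e$. Bast, Mehlhorn, Schäfer and Tamaki had obtained the logarithmic bound for large $c$. In the first part, we analyze the resolvent recursion near $0$ on a Galton–Watson tree without leaves. In the second, we turn this analysis into an expansion property of the Karp–Sipser core.

*Keywords:* random graphs, maximum matchings, spectral measure, local weak convergence, leaf removal.

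## 1. Introduction

This paper concerns the set of all maximum matchings of a sparse random graph. Fix $c>0$ and let $G=G(n,c/n)$. For a finite graph $H$, write $\nu(H)$ for its matching number, $\operatorname{def}(H)=|V(H)|-2\nu(H)$ for its deficiency, and $\operatorname{mm}(H)$ for its number of maximum matchings. Let $\mu$ be the limit of the empirical spectral measure of the adjacency matrix of $G$. Bordenave, Lelarge and Salez [4] computed $\mu(\{0\})$ and found the limit of $\operatorname{def}(G)/n$ given by Karp and Sipser [15]. We show that the rest of $\mu$ counts the maximum matchings.

**Theorem 1.** *For every $c>0$, the function $\log|x|$ is $\mu$-integrable on $\mathbb R\setminus\{0\}$, and in probability,*
$$\lim_{n\to\infty}\frac1n\log \operatorname{mm}(G)=s(c):=\int_{\mathbb R\setminus\{0\}}\log|x|\,d\mu(x).$$

Zdeborová and Mézard [24] predicted this entropy by letting the temperature tend to zero in the cavity solution of the monomer–dimer model. That solution is rigorous at positive temperature [5, 23]. This gives the upper bound in Theorem 1, and it counts matchings whose density is strictly below the maximum.

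The difficulty is to exchange the two limits, and local convergence cannot justify this. Abért, Csikvári, Frenkel and Kun [1] showed that the exchange can fail for regular bipartite graphs, although it is valid for regular bipartite expanders. It is also valid for bounded-degree trees (Mészáros [19]) and for random lifts of bipartite graphs (Lelarge [16]). To our knowledge, the case of $G(n,c/n)$ was open beyond the elementary range in which all components are small.

Our second result is about augmenting paths. Let $\Lambda(H)$ be the least $L$ such that every non-maximum matching of $H$ has an augmenting path with at most $L$ edges. We write whp for "with probability tending to $1$."

**Theorem 2.** (i) *If $c\ne e$, there is $C=C(c)$ such that $\Lambda(G)\le C\log n$ whp.*

(ii) *If $c=e$, then $\Lambda(G)/\log n\to\infty$ in probability.*

Motwani [21] proved a logarithmic bound for average degree at least $\log n$. Bast, Mehlhorn, Schäfer and Tamaki [3] extended it to constants $c$ larger than about $33$, and left the smaller supercritical values open. Theorem 2 decides the question for every $c$. In particular, the Micali–Vazirani algorithm [20] runs whp in time $O(n\log n)$ whenever $c\neq e$. A different algorithm, with linear expected time for large $c$, is given in [6].

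Theorem 1 rests on the following stability property, which holds even at $c=e$.

**Theorem 3.** *For all $c,\varepsilon>0$ there is $\xi>0$ such that whp every matching of $G$ of size at least $\nu(G)-\xi n$ differs from some maximum matching in at most $\varepsilon n$ edges.*

The method comes from [4]. There, the resolvent recursion is followed down the imaginary axis, an exchangeability computation selects among its degenerate limits, and leaf removal links the answer to the finite graph. Linial and Peled [17] carried this scheme over to homology, and Peled [22] used a related local approach for rigidity. We use it to show that on the core left by leaf removal, the recursion has no degenerate limit at all. Almost every edge of the core then has non-negligible weight in an almost perfect fractional matching, and this forces the core to expand.

The general principle that expansion gives short augmenting paths is borrowed from [3, 7, 14, 18, 21], and its use for entropy from [1]. The size and law of the core were found in [2, 15], and its matching number by Frieze and Pittel [8]. We rederive the little we need of these facts.

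Section 2 treats the recursion. Section 3 studies leaf removal and the core. Theorems 2 and 3 are proved in Section 4, and Theorem 1 in the Appendix.

## 2. Random matchings and the spectral measure

### 2.1. The recursion

For a finite graph $H$ and $z>0$, let
$$Z_H(z)=\sum_{M\text{ matching}}z^{|V(H)|-2|M|}.$$
Draw a matching with probability proportional to these weights. Let $U_z(H)$ be the expected number of uncovered vertices, and $p_z(e)$ the probability that the edge $e$ is used. Put $X(H,v)=Z_{H-v}(z)/Z_H(z)$. Splitting according to the state of $v$ gives the classical identities [9, 10]
$$X(H,v)=\Big(z+\sum_{u\sim v}X(H-v,u)\Big)^{-1},\qquad p_z(uv)=X(H,v)X(H-v,u),\tag{1}$$
and $v$ is uncovered with probability $zX(H,v)$.

Let $T$ be a Galton–Watson tree whose root has $D\sim F_*$ children and whose other vertices have $D'\sim F$ children. Here $F(k-1)=kF_*(k)/\mathbb ED$ and $\mathbb ED^2<\infty$. We use the following facts from [4, Propositions 4, 5 and 7]. Almost surely, the adjacency operator of $T$ is self-adjoint. If $\mu_T$ is its spectral measure at the root, then
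$$X_T=\int\frac{z}{z^2+x^2}\,d\mu_T(x)$$
satisfies $X_T=(z+\sum_iX_{T_i})^{-1}$, where the $T_i$ are the subtrees of the root. Moreover, $X_T$ is the limit of the same quantity for the truncations of $T$. When $F_*=\operatorname{Poisson}(c)$, we have $\mu=\mathbb E\mu_T$ [4, Corollary 12].

Write $X=X(z)$ for a variable distributed as the $X_{T_i}$, and $X',X_1,X_2,\dots$ for independent copies. Then
$$X\overset{d}{=}\Big(z+\sum_{i=1}^{D'}X_i\Big)^{-1}.\tag{2}$$
For $i\le D$, set
$$X_i'=\Big(z+\sum_{j\le D,\,j\ne i}X_j\Big)^{-1},\qquad p_i=\frac{X_i}{z+\sum_{j\le D}X_j}=\frac{X_iX_i'}{1+X_iX_i'}.$$
By the definition of $F$, for every bounded measurable $f$,
$$\mathbb E\sum_{i=1}^Df(X_i,X_i')=\mathbb ED\cdot\mathbb Ef(X,X').\tag{3}$$
The next lemma is known (see [5]); we include the short proof.

**Lemma 4.** *Let $H_n$ converge locally in probability to $T$, with average degree tending to $\mathbb ED$. For fixed $z>0$, in probability,*
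$$\frac{U_z(H_n)}{|V(H_n)|}\to\mathbb E\frac{z}{z+\sum_{i\le D}X_i}=\mathbb E\int\frac{z^2}{z^2+x^2}\,d\mu_T(x),$$
*and the empirical law of $(p_z(e))_{e\in E(H_n)}$ converges weakly to the law of $XX'/(1+XX')$.*

*Proof.* Suppose the ball of radius $r$ around $v$ is a tree. Iterating (1) expresses $X(H_n,v)$ through the tree recursion, with boundary values in $[0,1/z]$ at depth $r$. By monotonicity, $X(H_n,v)$ lies between the values for the truncations at depths $r-1$ and $r$. The same applies to each $X(H_n-v,u)$. Let $n\to\infty$, then $r\to\infty$, and use (1) and (3). ∎

### 2.2. Galton–Watson trees without leaves

Fix $\theta>0$, and let $F_*$ be the $\operatorname{Poisson}(\theta)$ law conditioned to be at least $2$. Denote its generating function by $\varphi_*$. The generating function of $F$ is $\varphi(x)=(e^{\theta x}-1)/(e^\theta-1)$. Set
$$a=\varphi'(1)=\frac{\theta}{1-e^{-\theta}},\qquad b=\varphi'(0)=\frac\theta{e^\theta-1},\qquad\text{so that}\quad ab=\Big(\frac{\theta/2}{\sinh(\theta/2)}\Big)^2<1.\tag{4}$$

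**Proposition 5.** *For this degree distribution, $\log X(z)$ is tight as $z\to0$.*

*Proof.* Write $\bar x=\varphi(1-x)$ and $\psi(x)=\bar{\bar x}$. Up to an additive constant, $\log\psi'(x)$ equals $\theta(1-\bar x)-\theta x$, which is strictly concave. Hence $\psi$ has at most three fixed points. They are $0$, $1$ and the solution $x_c$ of $\bar x=x$. Since $\psi'(0)=ab<1$, we have $\psi(x)<x$ on $(0,x_c)$.

Consider the function introduced in [4],
$$\Phi(x)=\varphi_*'(1)x\bar x+\varphi_*(1-x)+\varphi_*(1-\bar x)-1.$$
It satisfies $\Phi(0)=0$ and $\Phi'(x)=\varphi_*''(1-x)(\psi(x)-x)$. Therefore
$$\Phi(x_c)<0.\tag{5}$$

Take a sequence $z\to0$ along which $X(z)$ converges in law on $[0,\infty]$. Let $q$ and $q_0$ be the masses of the limit at $\infty$ and at $0$. Passing to the limit in (2) gives $q_0=1-\bar q$ and $q=\varphi(q_0)=\psi(q)$. Also $q+q_0\le1$, so $q\le x_c$. Thus either $q=q_0=0$, as desired, or $q=x_c$ and $q_0=1-x_c$.

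Suppose the second case holds. We may assume that each $X_i$ converges almost surely to $0$ or $\infty$. Let $J$ be the number of $i\le D$ with limit $\infty$. By (3) and exchangeability of $(X,X')$,
$$\mathbb E\sum_{i\le D}p_i\mathbf 1\{X_i>1\ge X_i'\}=\mathbb E\sum_{i\le D}p_i\mathbf 1\{X_i'>1\ge X_i\}.$$
Both sums lie in $[0,1]$. On $\{J\ge2\}$, all the $X_i'$ tend to $0$, and the left sum tends to $1$. On $\{J\ge1\}$, the right sum tends to $0$. Hence $\mathbb P(J\ge2)\le\mathbb P(J=0)$. But
$$\mathbb P(J=0)-\mathbb P(J\ge2)=2\varphi_*(1-x_c)+x_c\varphi_*'(1-x_c)-1=\Phi(x_c),$$
which contradicts (5). ∎

## 3. Leaf removal and the core

### 3.1. The algorithm

Let $G_0=G$. In round $t+1$, obtain $G_{t+1}$ from $G_t$ by deleting all vertices of degree at most $1$, together with their neighbors. The process stops at the *core* $K$, which is empty or has minimum degree at least $2$.

A deleted vertex has *type A* if its degree was at most $1$ when it was deleted, and *type B* otherwise. The one exception is an isolated edge, whose ends receive one type each. Let $A_t$ and $B_t$ be the sets of vertices of each type deleted in the first $t$ rounds. For each $v$ of type B, choose a neighbor $\ell(v)$ of type A deleted in the same round. The map $\ell$ is injective, and the construction has two properties:

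- all neighbors in $G$ of a vertex of $A_t$ lie in $B_t$;
- a vertex of type A has at most one neighbor that was not deleted in a strictly earlier round, and for $\ell(v)$ this neighbor is $v$.

We will often use the fact that if $|M'|>|M|$, then $M\triangle M'$ contains $|M'|-|M|$ disjoint augmenting paths for $M$ [12].

**Lemma 6.** (i) *$\nu(G)=|B_t|+\nu(G_t)$ and $\operatorname{def}(G)=|A_t|-|B_t|+\operatorname{def}(G_t)$.*

(ii) *If a matching misses $v\in B_t$, it has an augmenting path of length at most $2t-1$ from $v$ to $A_t$, contained in $A_t\cup B_t$.*

(iii) *$\Lambda(G)\le\Lambda(G_t)+4t$.*

*Proof.* (i) Every edge outside $G_t$ meets $B_t$, and the edges $v\ell(v)$, $v\in B_t$, form a matching.

(ii) Go from $v$ to $\ell(v)$. If $\ell(v)$ is covered, its mate has type B and was deleted earlier than $v$. Continue from this mate in the same way.

(iii) Let $M$ be non-maximum and put $M_1=M\cap E(G_t)$. If $M_1$ is maximum in $G_t$, then by (i), $M$ misses a vertex of $B_t$ or has an edge inside $B_t$. In the first case apply (ii). In the second, remove that edge and apply (ii) twice.

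Otherwise, take an augmenting path for $M_1$ in $G_t$ of length at most $\Lambda(G_t)$. Remove the at most two edges of $M$ joining its ends to $B_t$, augment along it, and apply (ii) to the freed vertices of $B_t$. In all cases we gain an edge by changing at most $\Lambda(G_t)+4t$ edges. ∎

### 3.2. Degrees after $t$ rounds

Replace the edges of $G_t$ by any other simple graph with the same degrees. The first $t$ rounds are unchanged, because they depend only on degrees and on edges at deleted vertices. Hence $G_t$, and likewise $K$, is uniform given its degree sequence.

We may therefore compute in the configuration model. In all our applications it has $m=\Theta(n)$ edges and $\sum d_v^2=O(n)$, so it is simple with probability bounded away from $0$ [13]. When its degree distribution and mean degree converge, it converges locally in probability to the corresponding Galton–Watson tree [11]. We also recall that whp $G$ has maximum degree at most $\log n$, and that its squared degrees are uniformly integrable.

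Following [4, 15], define $\alpha_0=0$ and
$$\omega_t=e^{-c\alpha_t},\qquad\alpha_{t+1}=e^{-c\omega_t},\qquad\theta_t=c(\omega_t-\alpha_t),\qquad\sigma_t=c(\omega_{t-1}-\omega_t).$$

**Lemma 7.** *For fixed $t\ge1$, the number of vertices of degree $j$ in $G_t$, divided by $n$, converges in probability to*
$$\omega_te^{-\theta_t}\times\begin{cases}\theta_t^j/j!,&j\ge2,\\ \theta_t(1-e^{-\sigma_t}),&j=1,\\ \mathbb P(\operatorname{Poisson}(\sigma_t)\ge2),&j=0.\end{cases}$$

*Proof.* By local convergence, we may work on the Poisson Galton–Watson tree. Run the algorithm on the subtree of a vertex $v$, with an extra parent that is never deleted. Say that $v$ is *light by time $t$* if it has degree $1$ in one of $G_0,\dots,G_{t-1}$. Say that it is *taken by time $t$* if it is deleted in the first $t$ rounds because of a child of degree $1$.

These states exclude each other. A vertex is taken by time $t$ exactly when some child is light by time $t$. It is light by time $t+1$ exactly when all its children are taken by time $t$. The two probabilities at time $t$ are thus $\alpha_t$ and $1-\omega_t$.

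Until the root is deleted, its children evolve in this way. So the root belongs to $G_t$ exactly when no child is light by time $t$ and at least two children are not taken by time $t-1$. The light children, the children taken in round $t$, and the children still present in $G_t$ have independent Poisson counts, of means $c\alpha_t$, $\sigma_t$ and $\theta_t$. The formula follows. ∎

For a degree sequence with $n_j$ vertices of degree $j$ and sum $2m$, put
$$\hat a=\frac{\sum_vd_v(d_v-1)}{2m},\qquad\hat b=\frac{2n_2}{2m},\qquad\hat u=\frac{n_1}{2m}.$$
Since $e^{-\theta_t-\sigma_t}=\alpha_t/\omega_t$, Lemma 7 gives for $G_t$, in probability,
$$\frac{2m}n\to\frac{\theta_t^2}c,\qquad\hat a\to c\omega_t,\qquad\hat b\to c\omega_te^{-\theta_t},\qquad\hat u\to c\omega_te^{-\theta_t}\frac{1-e^{-\sigma_t}}{\theta_t}.\tag{6}$$
All four limits are positive.

The sequence $\alpha_t$ increases to the smallest fixed point $\alpha$ of $g(x)=\exp(-ce^{-cx})$, and $\omega_t$ decreases to $\omega=e^{-c\alpha}$. In particular $\sigma_t\to0$. Let $x_0$ solve $x_0=e^{-cx_0}$; then $cx_0-1$ has the sign of $c-e$. There are two regimes.

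- If $c\le e$, then $g'\le1$, with equality at no more than one point. So $\alpha=\omega=x_0$ and $\theta_t\to0$.
- If $c>e$, then $g'(x_0)=(cx_0)^2>1$, so $\alpha<x_0<\omega$ and $\theta:=c(\omega-\alpha)>0$. From $\omega=\alpha e^\theta$ we get $c\omega=a$ and $c\omega e^{-\theta}=b$, with $a,b$ as in (4).

### 3.3. Alternating forests

In this subsection $c>e$. An *alternating forest* in a graph is a rooted subforest in which every vertex of odd depth has exactly one child. Vertices of odd depth are *inner* and the others are *outer*. The *size* $s$ is the number of outer vertices. The *excess* is $\sum_{v\text{ outer}}(d_v-2)$, with degrees taken in the ambient graph.

A forest of size $s$ with $r$ roots has $2s-r$ vertices and $2(s-r)$ edges, and each edge has exactly one outer end. Therefore
$$\#\{\text{half-edges at outer vertices not used by the forest}\}=\text{excess}+2r.\tag{7}$$

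By (4), we can fix $\zeta\in(0,1)$ with $\lambda_0:=a(b+2\zeta)<1$. Call a degree sequence on at most $n$ vertices *admissible* if
$$2m\ge\frac{\theta^2n}{2c}\qquad\text{and}\qquad\hat a\,(\hat b+\zeta+\hat u/\zeta)\le\lambda_0.$$
By (6), there is $t_0$ such that the degree sequence of $G_{t_0}$ is admissible whp.

**Lemma 8.** *There are $\gamma,\delta,\lambda\in(0,1)$ with the following properties. Call a forest of size $s$* thin *if its excess is at most $\gamma s$.*

(i) *In the configuration model with an admissible degree sequence, and for $10r/\gamma\le s\le\delta n$, the expected number of thin alternating forests of size $s$ with $r$ roots is at most $\binom nr\lambda^s$.*

(ii) *Whp, every set $U$ of at most $5\delta n$ vertices of $G$ spans at most $(1+\gamma/50)|U|$ edges.*

*Proof.* (i) List the forest in breadth-first order, with the roots in increasing order and the children ordered by half-edges. It is determined by four pieces of data.

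1. The set of roots. There are at most $\binom nr$ choices.
2. For each inner vertex, the ordered pair of half-edges leading to its parent and its child. There are at most $(2m\hat a)^{s-r}$ choices.
3. For each non-root outer vertex, the half-edge leading to its parent. Among these vertices, the number with degree at least $3$ exceeds the number with degree $1$ by at most $\gamma s+2r\le2\gamma s$. Giving these two kinds the weights $\zeta$ and $1/\zeta$ bounds the number of choices by $\zeta^{-2\gamma s}\big(2m(\hat b+\zeta+\hat u/\zeta)\big)^{s-r}$.
4. The unused half-edges at outer vertices. By (7), we choose at most $2\gamma s$ among at most $3s$. This gives at most $e^{3sh(2\gamma/3)}$ choices, where $h$ is the binary entropy function.

The $2(s-r)$ prescribed pairs occur with probability at most $(2m-4s)^{-2(s-r)}$. The expectation is therefore at most
$$\binom nr\Big[\lambda_0^{1-\gamma}\zeta^{-2\gamma}e^{3h(2\gamma/3)}(1-2\delta n/m)^{-2}\Big]^s.$$
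The bracket is bounded by some $\lambda<1$ once $\gamma$ and $\delta$ are small.

(ii) The expected number of violating sets of size $j$ is at most $\big(C(j/n)^{\gamma/50}\big)^j$, with $C=C(c)$. After decreasing $\delta$, the sum over $j\le5\delta n$ tends to $0$. ∎

We fix $\gamma,\delta,\lambda$ from now on. Summing (i) over $r$ and $s$ yields a constant $C_0\ge10/\gamma$ such that, for admissible degree sequences, whp
$$\text{no thin forest with $r$ roots has size }s\in[C_0r\log(en/r),\ \delta n].\tag{8}$$
Put $s_0=\lceil C_0\log(en)\rceil$.

**Lemma 9.** *Assume the event in Lemma 8(ii). In a subgraph of $G$, let $\mathcal F$ be an alternating forest that is not thin, with $r$ roots and size $s\in[10r/\gamma,\delta n]$. Let $\mathcal F'$ be empty, or an alternating forest disjoint from $\mathcal F$ with the same $r$ and $s$. Then the outer vertices of $\mathcal F$ have at least $\gamma s/4$ neighbors outside $\mathcal F\cup\mathcal F'$.*

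*Proof.* Let $Y$ be the set of these neighbors, and suppose $|Y|<\gamma s/4$. The set $U=V(\mathcal F)\cup V(\mathcal F')\cup Y$ has at most $5s$ vertices. By (7), it spans at least $\gamma s/2+r$ edges besides those of the two forests. Hence
$$e(U)-|U|\ge\gamma s/2-r-|Y|>\gamma s/10\ge\gamma|U|/50,$$
a contradiction. ∎

### 3.4. The number of rounds

Let $O_t=V(G_t)\setminus V(K)$.

**Proposition 10.** *For every $c>0$, $|O_t|/n$ converges in probability to a constant $w_t$, and $w_t\to0$ as $t\to\infty$. If $c\le e$, then $|V(K)|/n\to0$ in probability.*

*If $c>e$, the algorithm stops whp within $t_0+s_0$ rounds, and $|V(K)|/n$ has a positive limit. Moreover, the degree distribution of $K$ converges, together with its second moment, to the law $F_*$ of Section 2.2.*

*Proof.* For $c\le e$, Lemma 7 shows that the limit of $|V(G_t)|/n$ tends to $0$ as $t\to\infty$. This gives the claims in that case.

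Let $c>e$. For a vertex $u$ of type A deleted after round $t_0$, build an alternating tree in $G_{t_0}$ rooted at $u$, as follows. Whenever an outer vertex has a neighbor $v$ outside the tree that was deleted in a strictly earlier round, attach $v$ and its child $\ell(v)$. The final set of outer vertices satisfies
$$\Omega(u)=\{u\}\cup\bigcup_v\Omega(\ell(v)),$$
where $v$ ranges over the neighbors of $u$ in $G_{t_0}$ deleted before $u$.

All edges at outer vertices stay inside the tree, except possibly one at the root. If $s=|\Omega(u)|\le\delta n$, then (7) and Lemma 8(ii) give
$$2s-2+\tfrac12(\text{excess}+1)\le(1+\gamma/50)(2s-1).$$
So the tree is thin whenever $10/\gamma\le s\le\delta n$. By (8), no $|\Omega(u)|$ lies in $[s_0,\delta n]$. Degrees are at most $\log n$, so induction on the round of $u$ shows that $|\Omega(u)|<s_0$ for every $u$.

If $u$ is deleted in round $t_0+j$ with $j\ge2$, it lost a neighbor in the previous round. Hence $|\Omega(u)|\ge j$ by induction, and the algorithm stops within $t_0+s_0$ rounds.

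For $j\ge10/\gamma$, it also follows that whp $|O_{t_0+j}|$ is at most twice the number of thin trees with size in $[j,\delta n]$. Given a typical degree sequence, this number has expectation $O(n\lambda^j)$. By Markov's inequality and Lemma 7, $|V(K)|/n$ converges to the limit, as $t\to\infty$, of the densities of $G_t$. The degree statistics follow from Lemma 7 and uniform integrability. ∎

### 3.5. Expansion of the core

Let $c>e$. By Proposition 10, the degree sequence of $K$ is admissible whp, so (8) applies to $K$. Write $N(S)$ for the set of vertices of $K$ with a neighbor in $S$; it may intersect $S$.

Put $\rho=\lceil(\log\log n)^2\rceil$. Call a vertex of $K$ *exceptional* if its ball of radius $2\rho$ in $K$ contains a cycle, or if it is the root of a thin tree with size in $[\rho,\delta n]$. Let $\mathcal E$ be the set of exceptional vertices. It contains every component of $K$ that is a cycle. Finally, call an alternating tree *closed* if its outer vertices have no neighbor outside it.

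**Proposition 11.** (i) *$\operatorname{def}(K)/n\to0$ in probability.*

(ii) *For every $\delta_1>0$ there is $\eta>0$ such that whp $|N(S)|\ge|S|+\eta n$ whenever $S$ and $V(K)\setminus S$ both have at least $\delta_1n$ vertices.*

(iii) *Whp, $|\mathcal E|\le n/\log^3n$.*

(iv) *Whp, every closed tree in $K$ of size at most $s_0$ is a path whose outer vertices have degree $2$ and whose ends are adjacent.*

*Proof.* (i) We have $\operatorname{def}(K)\le U_z(K)$. By Lemma 4 and Proposition 5, the limit of $U_z(K)/n$ tends to $0$ with $z$.

(ii) Fix $\varepsilon>0$. By Lemma 4 and Proposition 5, we can choose first $\tau>0$ and then $z>0$ so that whp at most $\varepsilon n$ edges have $p_z(e)<\tau$, and $U_z(K)\le\varepsilon\tau n$. Take $\eta=\varepsilon\tau$, and suppose $|N(S)|<|S|+\eta n$. Summing over oriented edges,
$$\sum_{u\notin S,\ v\in N(S)}p_z(uv)\le|N(S)|-|S|+U_z(K)\le2\varepsilon\tau n.$$
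So at most $3\varepsilon n$ edges appear in this sum. Give each vertex $v$ the color $(\mathbf 1_S(v),\mathbf 1_{N(S)}(v))$. Every other edge joins a color $(i,j)$ to the color $(j,i)$.

We show that whp no such coloring exists if $\varepsilon$ is small. For a fixed coloring $\chi$, let $\pi_\iota$ be the fraction of half-edges of color $\iota$. The assumption on $S$ gives $\max_\iota\pi_\iota\le1-\delta_2$, for a constant $\delta_2>0$ independent of $\varepsilon$.

Choose the half-edges of the at most $3\varepsilon n$ violating edges and pair them. Then pair the rest within $(0,0)$, within $(1,1)$, and between $(0,1)$ and $(1,0)$. By Stirling's formula, the probability that $\chi$ has the required property is at most
$$e^{o_\varepsilon(1)n+O(\log n)}\prod_\iota\pi_\iota^{m\pi_\iota}=e^{o_\varepsilon(1)n+O(\log n)}\prod_v\pi_{\chi(v)}^{d_v/2}.$$
There are polynomially many vectors $\pi$. For each of them, the sum of the last product over colorings is at most
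$$\prod_v\sum_\iota\pi_\iota^{d_v/2}\le\prod_v(1-\delta_2)^{d_v/2-1}=(1-\delta_2)^{m-|V(K)|}.$$
Since $m-|V(K)|=\Theta(n)$, the total is exponentially small for small $\varepsilon$.

(iii) In $G$, the expected number of vertices whose ball of radius $2\rho$ contains a cycle is $e^{O(\rho)}$. Lemma 8(i) bounds the expected number of the other exceptional vertices by $O(n\lambda^\rho)$. Apply Markov's inequality.

(iv) Let a closed tree of size $s\le s_0$ have $q$ non-tree edges at its outer vertices. By (7), $q\ge1$, and at most $2q$ outer vertices have degree larger than $2$. Encode the tree as in Lemma 8, recording the positions of these vertices and the $q$ extra pairs. Since $\hat a\hat b\le1$ and $q\le s_0\log n$, the expected number of such trees is at most
$$2n(\hat a\hat b)^{s-1}\left(\frac{(s+1)^2(2s\log n)^2}{2m\,\hat b^{2}}\right)^q\le2n\left(\frac{(\log n)^{O(1)}}n\right)^q.$$
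The sum over $s\le s_0$ and $q\ge2$ tends to $0$. If $q=1$, then (7) shows that the excess is $0$ and that the extra edge joins two outer vertices. This is the stated structure. ∎

## 4. Main results: short augmenting paths

### 4.1. Augmenting paths in the core

**Proposition 12.** *Let $c>e$. There is $C$ such that whp:*

(i) *$\Lambda(K)\le C\log n$;*

(ii) *every matching of $K$ missing $k\ge n/\log^2n$ vertices has an augmenting path of length at most $C\log(en/k)$.*

*Proof.* We work on the events established in Section 3. Take $\eta\le\delta/4$ as in Proposition 11(ii) with $\delta_1=\delta/8$. Given a matching $M$, call its uncovered vertices *holes*. An *$M$-forest* is an alternating forest whose roots are holes and in which each inner vertex is matched to its child. Switching $M$ along the path from a root to an outer vertex moves the hole to that vertex.

(i) If $M$ has more than $\eta n/8$ holes, then by Proposition 11(i) it has linearly many disjoint augmenting paths. One of them has bounded length. By (8), components of $K$ that are cycles have fewer than $2s_0$ vertices. It therefore suffices to prove the following.

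*Claim. If $M$ has at most $\eta n/8$ holes, two of which lie outside the cycle components, then a larger matching can be obtained by changing $O(\log n)$ edges.*

All trees below have depth $O(\log n)$. If an outer vertex is adjacent to a hole outside its tree, we are done, so we assume that this never happens.

*Step 1: moving a hole.* Let $x$ be a hole outside the cycle components. Grow an $M$-tree from $x$, one matched pair at a time, until it has size $s_0$.

If the tree becomes closed first, Proposition 11(iv) shows that it spans an odd cycle on which $M$ misses only $x$. This cycle is not a component, so it has a vertex of degree at least $3$. Move the hole there along the cycle and start again. By Proposition 11(iv), the new tree cannot become closed before reaching size $s_0$.

From size $s_0$ on, (8) and Lemma 9 provide $\gamma s/4$ neighbors outside the tree. They lie on at least $\gamma s/8$ edges of $M$. Attach $\lfloor\gamma s/16\rfloor$ of these edges at each stage. Each stage adds at most $2$ to the depth, and after $O(\log n)$ stages the size is at least $\delta n/2$. Thus $x$ can be moved to any of $\delta n/2$ vertices by changing $O(\log n)$ edges, while the other holes stay in place.

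*Step 2: two disjoint trees.* Use Step 1 to move the first hole to some $x\notin\mathcal E$. Then move the second to some $y\notin\mathcal E$ at distance more than $4\rho$ from $x$. This is possible because $|\mathcal E|=o(n)$ and balls of radius $4\rho$ have $n^{o(1)}$ vertices. We still call the matching $M$.

The balls of radius $2\rho$ around $x$ and $y$ are disjoint trees, and $K$ has minimum degree at least $2$. So we can grow disjoint $M$-trees $\mathcal F_x,\mathcal F_y$ of size $\rho$. Since $x,y\notin\mathcal E$, no extension of either tree to a size $s\le\delta n$ is thin.

When both have size $s$, Lemma 9 offers each of them at least $\gamma s/8$ edges of $M$ outside their union. We attach $\lfloor\gamma s/16\rfloor$ edges to each, keeping the trees disjoint. This multiplies $s$ by at least $1+\gamma/32$. After $O(\log n)$ stages, the common size lies in $[\delta n/2,\delta n]$. Let $S_x,S_y$ be the two sets of outer vertices.

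Choose a constant $R$ with $4\delta(1+\gamma/32)^{-R}\le\eta/8$. Call a vertex of the trees *young* if it was added in the last $R$ stages, and *old* otherwise. There are at most $\eta n/8$ old vertices. Each path from a root consists of old vertices followed by at most $2R$ young ones.

*Step 3: joining the trees.* Let $W$ consist of the holes, the old vertices, the exceptional vertices and all their mates. Then $|W|\le\eta n/2$. Define
$$Q_0=S_x\setminus W,\qquad Q_{j+1}=Q_j\cup\{\text{mates of the vertices of }N(Q_j)\setminus W\}.$$
We have $|Q_0|\ge\delta n/4$. As long as $Q_j$ misses at least $\delta n/8$ vertices,
$$|Q_{j+1}|\ge|N(Q_j)|-|W|\ge|Q_j|+\eta n/2.$$
So for some $j\le L:=\lceil2/\eta\rceil$, the set $Q_j$ misses fewer than $\delta n/8$ vertices. Applying Proposition 11(ii) to a suitable subset of $Q_j$ shows that $N(Q_j)$ misses at most $\delta n/8$ vertices. In particular it meets $S_y\setminus W$.

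This yields an alternating walk $P$ of length at most $2L+1$, avoiding $W$, from some $u\in S_x$ to some $v\in S_y$. We may assume that its first and last edges are not in $M$. Indeed, steps that traverse an edge of $M$ and return can be dropped, and a final edge of $M$ leading back to $v$ can be removed together with its preceding copy.

Extend $P$ at both ends by the young parts of the tree paths to $u$ and $v$. The result is an alternating, hence non-backtracking, walk of length at most $4R+2L+1\le2\rho$ through $u\notin\mathcal E$. It lies in a ball that is a tree, so it is a path. It contains no old vertex. Adding the old parts of the two tree paths gives an augmenting path from $x$ to $y$ of length $O(\log n)$. This proves the claim and (i).

Applied to a maximum matching, the claim also gives
$$\operatorname{def}(K)\le|\mathcal E|+1\le1+n/\log^3n.\tag{9}$$

(ii) Take the $r\ge k/2$ non-exceptional holes as roots of an $M$-forest, which we grow in stages. Let $S$ be its set of outer vertices after $j$ stages, put $s=|S|$, and let $Y$ be the set of neighbors of $S$ outside the forest. Assume $4j+3\le2\rho$.

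Suppose that $S$ spans an edge, or $Y$ contains a hole, or $Y$ contains two mates. In each case we get an alternating walk of length at most $4j+3$ from a root to a hole. It lies in a ball that is a tree, so it is an augmenting path.

Otherwise, we attach all of $Y$ with its mates. The size increases by $|Y|=|N(S)|-s+r$, and we have three lower bounds:

- Always $|N(S)|\ge s-\operatorname{def}(K)$, so $|Y|\ge r/2$ by (9).
- If $C_0r\log(en/r)\le s\le\delta n$, then $|Y|\ge\gamma s/4$ by (8) and Lemma 9.
- If $s\ge\delta n$, then $|Y|\ge\eta n$ by Proposition 11(ii). This applies because $S$ is independent, so its complement contains $N(S)$.

The size would thus exceed $n$ after $O(\log(en/k))$ stages. This number is $O(\log\log n)=o(\rho)$, so an augmenting path is found before then. ∎

### 4.2. Proof of Theorem 2

For $c>e$, combine Lemma 6(iii), Proposition 10 and Proposition 12(i).

For $c<e$, fix $t$ with $c\omega_t<1$. In the configuration model for $G_t$, the expected number of paths with $L=O(\log n)$ edges is $O(n\hat a^{L-1})$. By (6), whp $G_t$ has no path longer than $C\log n$, for a suitable $C$. Lemma 6(iii) concludes the proof of (i).

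Now let $c=e$ and fix $C>0$. Here $c\omega_te^{-\theta_t}\to1$, so we can fix $t$ with $c\omega_te^{-\theta_t}>e^{-1/(4C)}$. Let $L=2\lceil(C/2)\log n\rceil$.

In the configuration model for $G_t$, start from an untouched vertex of degree $1$. Reveal pairs one at a time, for at most $L+1$ steps, continuing only while we meet untouched vertices of degree $2$. Perform $\lfloor\sqrt n\rfloor$ such trials; together they touch $o(n)$ half-edges. By (6), each trial has conditional probability at least $n^{-1/3}$ of revealing a component that is a path on $L+2$ vertices. So whp $G_t$ has such a component.

Let $M$ consist of the edges $v\ell(v)$ for $v\in B_t$, a maximum matching of the other components of $G_t$, and the matching of this path that misses only its two ends. By Lemma 6(i), $|M|=\nu(G)-1$.

An augmenting path for $M$ cannot use an edge $v\ell(v)$ with $v\in B_t$. If it did, then following it from $v$ to $\ell(v)$ and onward, it would alternate between $A_t$ and covered vertices of $B_t$ and could never end. Thus it lies in $G_t$, so it is the whole path component. Hence $\Lambda(G)>C\log n$ whp, which proves (ii). ∎

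### 4.3. Proof of Theorem 3

**Lemma 13.** *For every $c>0$, there are constants $\varepsilon_t=o(1/t)$ such that, for each fixed $t\ge1$, $\operatorname{def}(G_t)\le\varepsilon_tn$ whp.*

*Proof.* Put $\kappa_i=\alpha_{i+1}-\alpha_i$. In round $i+1$, the quantity $|A_i|-|B_i|$ increases by at most the number of isolated vertices of $G_i$, plus the number of pairs of degree-one vertices of $G_i$ with a common neighbor. By Lemma 7 and its proof, the limiting densities of these two counts are at most $\sigma_i^2/2$ and $(c\kappa_i)^2/2$. Also $\sigma_i\le c^2\kappa_{i-1}$.

For $t'>t$, we have $\operatorname{def}(G_{t'})\le|O_{t'}|+\operatorname{def}(K)$. By Propositions 10 and 11(i), this is at most $(w_{t'}+o(1))n$ whp. Applying Lemma 6(i) and taking $t'$ large, we may choose
$$\varepsilon_t=(c^2+c^4)\sum_{i\ge t-1}\kappa_i^2.$$
The function $g$ is analytic, with $g(x)>x$ on $[0,\alpha)$ and $g(\alpha)=\alpha$. So $g'<1$ just to the left of $\alpha$, and $\kappa_i$ is eventually decreasing. Being summable, it is $o(1/i)$, and the lemma follows. ∎

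Fix $t$ and $\xi$, and let $|M|\ge\nu(G)-\xi n$. Split $M$ into four parts: the edges $M_1$ inside $G_t$, the edges $M_2$ between $A_t$ and $B_t$, a set of $e_1$ edges between $B_t$ and $G_t$, and a set of $e_2$ edges inside $B_t$. By Lemma 6(i),
$$|M_2|+e_1+2e_2\le|B_t|,\qquad|M_1|\ge\nu(G_t)-\xi n,\qquad|M_2|+e_1+e_2\ge|B_t|-\xi n.$$
It follows that $e_2\le\xi n$ and $e_1\le|V(G_t)|-2|M_1|\le(\varepsilon_t+2\xi)n$. Hence $M_2$ misses at most $(\varepsilon_t+4\xi)n$ vertices of $B_t$.

Discard the $e_1+e_2$ edges, and use Lemma 6(ii) to extend $M_2$ to a matching of $B_t$ into $A_t$. This changes at most $(2t+1)(\varepsilon_t+4\xi)n$ edges.

Next, replace the edges of $M_1$ that meet $O_t$ by the edges $v\ell(v)$, for $v\in O_t$ of type B. This changes at most $2|O_t|$ edges. The part of $M_1$ inside $K$ has size at least $\nu(K)-\xi n-|O_t|$. So whp it misses at most $\xi'n$ vertices of $K$, where $\xi'=3(\xi+w_t)$.

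It remains to make this part maximum in $K$. For $c\le e$, this changes $o(n)$ edges. For $c>e$, Proposition 12 bounds the number of changes by
$$\sum_{k\le\xi'n}C\log\frac{en}k+\frac n{\log^2n}\,C\log n\le C\xi'\log(e^2/\xi')\,n+o(n).$$
By Lemma 6(i), the resulting matching is maximum in $G$. Since $t\varepsilon_t\to0$ and $w_t\to0$, the total number of changes is at most $\varepsilon n$ if we take $t$ large and then $\xi$ small. ∎

## 5. Conclusion

Theorem 2 also has a consequence for sampling. Let $m_k$ be the number of matchings of size $k$, and write $\nu=\nu(G)$. Whp, $G$ has only polynomially many paths of length at most $C\log n$. For $c\ne e$, augmenting along such a path therefore gives $m_{\nu-1}\le n^{O(1)}m_\nu$. This is the condition under which the chain of Jerrum and Sinclair [14] samples maximum matchings almost uniformly in polynomial time.

Several questions are not settled here. We have not determined the order of $\Lambda(G)$ at $c=e$. We have not treated the bipartite model, where Proposition 11(ii) would need a different form. Finally, the formula for $s(c)$ suggests that the product of the absolute values of the nonzero adjacency eigenvalues is also $e^{ns(c)+o(n)}$. Our argument uses the absence of cancellations among matchings and does not prove this.

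## Appendix: Proof of Theorem 1

Let $Z=Z_G$ and
$$\tilde Z(z)=z^{-\operatorname{def}(G)}Z(z)=\sum_{j\ge0}m_{\nu-j}z^{2j}.$$
Whp, $G$ has at most $cn$ edges. For each $\xi>0$, we then have, for all sufficiently small $z$,
$$\sum_{j>\xi n}m_{\nu-j}z^{2j}\le2^{cn}z^{2\xi n}\le e^{-n}.\tag{10}$$
In particular, $\operatorname{def}(G)\le U_z(G)\le\operatorname{def}(G)+2\xi n+1$. Lemma 4 and the limit $z\to0$ recover the known fact that $\operatorname{def}(G)/n\to\mu(\{0\})$ in probability.

Since $zZ'(z)/Z(z)=U_z(G)$ and $Z(z)\sim z^n$ as $z\to\infty$,
$$\log\frac{Z(z)}{z^n}=\int_z^\infty\frac{n-U_y(G)}{y}\,dy.$$
By (1), $0\le n-U_y(G)\le2|E(G)|/y^2$. Lemma 4 and dominated convergence give
$$\frac1n\log Z(z)\to\frac12\int\log(z^2+x^2)\,d\mu(x)$$
in probability. Consequently,
$$\frac1n\log\tilde Z(z)\to s_z:=\frac12\int_{\mathbb R\setminus\{0\}}\log(z^2+x^2)\,d\mu(x).\tag{11}$$
The measure $\mu$ has second moment $c$, and $s_z\ge0$ because $\tilde Z\ge1$. By monotone convergence, $\log|x|$ is integrable on $\mathbb R\setminus\{0\}$ and $s_z\downarrow s(c)$ as $z\downarrow0$. As $\operatorname{mm}(G)\le\tilde Z(z)$, the upper bound follows.

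For the lower bound, fix $\varepsilon\in(0,c/2)$, take $\xi$ from Theorem 3, and choose $z<1$ for which (10) holds. Whp, every matching of size at least $\nu-\xi n$ is obtained from a maximum matching by changing at most $\varepsilon n$ edges. There are at most $e^{cnh(\varepsilon/c)}$ ways to choose these edges, so
$$\tilde Z(z)\le\operatorname{mm}(G)\,e^{cnh(\varepsilon/c)}+e^{-n}\le2\operatorname{mm}(G)\,e^{cnh(\varepsilon/c)}.$$
By (11) and $s_z\ge s(c)$, whp
$$\frac1n\log\operatorname{mm}(G)\ge s(c)-ch(\varepsilon/c)-\varepsilon.$$
Letting $\varepsilon\to0$ completes the proof. ∎
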